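\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsfonts}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf{Q}}\newcommand{\Z}{\mathbf{Z}}\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}\newcommand{\F}{\mathbf{F}}\newcommand{\T}{\mathbf{T}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cX}{\mathcal{X}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\ov}{\overline}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Jac}{Jac}
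\DeclareMathOperator{\Cl}{Cl}

\begin{document}
\title{The number of elliptic curves with given $p$-torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a number field $K$. For every prime $p\ge 7$, we prove that only $O(p^3\log p)$ elliptic curves over $K$ have $p$-torsion isomorphic to $E[p]$ as a Galois module. The implied constant depends only on $K$ and the primes of bad reduction of $E$. The proof combines an Eisenstein descent on a small part of the Jacobian of a twist of $X(p)$ with Hecke-equivariant forms of the inequalities of Mumford and Vojta. As a consequence, the equation $ax^2+by^3=cz^p$ has $O(p^3\log p)$ solutions with $x$ and $y$ coprime.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Mazur \cite{M77} used the Eisenstein ideal for two purposes. The first was to determine the rational torsion subgroup of $J_0(N)$ for prime $N$. Ohta \cite{Oh14} and Yoo \cite{Yoo} extended this to composite levels away from certain primes, and a proof of the whole generalized Ogg conjecture has recently been given by Najman, Nie, Wei, Zhu and Zou \cite{NNWZZ}. The second purpose was to bound the Mordell--Weil rank of a quotient of the Jacobian, and thereby to control the rational points of the curve. This is how Mazur determined the possible torsion subgroups and prime isogeny degrees of elliptic curves over $\Q$. We pursue the second use, for a question raised in \cite{M78}.

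Two elliptic curves $E$ and $E'$ over a number field $K$ are \textit{$p$-congruent} if $E[p]\simeq E'[p]$ as Galois modules. The following is one form of the Frey--Mazur conjecture (cf.\ \cite{Da95}).

\begin{conjecture}[Frey--Mazur]\label{conj: FM}
Let $E$ be an elliptic curve over $K$. If $p$ is large enough, then every elliptic curve over $K$ which is $p$-congruent to $E$ is isogenous to $E$.
\end{conjecture}

The curves $p$-congruent to $E$ give rational points on two twists of the modular curve $X(p)$, whose genus $g$ is about $p^3/24$. Here is what is known about them.
\begin{enumerate}
\item For $p=3$ and $p=5$ they form infinite families, written down by Rubin and Silverberg (1995) \cite{RS95}.
\item For each $p\ge7$ they are finite in number, by Faltings (1983) \cite{Fa83}. Non-isogenous $p$-congruent pairs over $\Q$ were found for $p=7$ by Kraus and Oesterl\'e (1992) \cite{KO92}, and exist for $p$ as large as $17$; see Fisher \cite{Fi}.
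\item The analogue of Conjecture \ref{conj: FM} over complex function fields is a theorem of Bakker and Tsimerman (2016) \cite{BT16}.
\item\label{rank} The number of rational points on a curve of genus $g\ge2$ is bounded in terms of $g$ and the rank of the Jacobian, by Dimitrov, Gao and Habegger (2021) \cite{DGH} and K\"uhne \cite{Ku}. Yu, Yuan and Zhou \cite{YYZ} made the bound explicit. It is exponential in the rank.
\end{enumerate}
For a twist of $X(p)$, the rank of the Jacobian is out of reach. The Tate module involves modular forms twisted by Artin representations of dimension about $p$, which in general have non-solvable image, and a direct descent bounds the rank only by a quantity exponential in $g$. So the bound obtained from \eqref{rank} is at least doubly exponential in $p$.

Our main theorem replaces it by a polynomial.

\begin{theorem}\label{thm: main}
Let $K$ be a number field and let $S$ be a finite set of primes of $K$. There is a constant $C=C(K,S)$ with the following property. Let $p\ge 7$ be a prime, and let $E$ be an elliptic curve over $K$ such that $E[p]$ is unramified outside $S$ and $p$. Then, up to $K$-isomorphism, at most
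\begin{equation*}
C\,p^3\log p
\end{equation*}
elliptic curves over $K$ are $p$-congruent to $E$.
\end{theorem}

Because the constant is uniform in $E$, we also obtain a quantitative form of a theorem of Darmon and Granville \cite{DG95}.

\begin{corollary}\label{cor: Fermat}
Fix non-zero integers $a,b,c$. For a prime $p\ge7$, the equation
\begin{equation*}
ax^2+by^3=cz^p
\end{equation*}
has $O(p^3\log p)$ solutions in non-zero integers with $\gcd(x,y)=1$. Over all primes $p\ge 7$ together, there are $O((\log B)^4)$ such solutions with $1<|z|^p\le B$.
\end{corollary}

A few comments on the theorem are in order.
\begin{enumerate}[(a)]
\item We do not prove Conjecture \ref{conj: FM}, which predicts a bound independent of $p$. To our knowledge, no bound polynomial in $p$ has been published for a general $E$, even over $\Q$.
\item The theorem is unconditional. It assumes nothing about ranks, about the modularity of $E$, or about the image of Galois on $E[p]$.
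\item The part of the Jacobian that we control has dimension of order $p^2$, so it is a vanishing proportion of the whole. We only show that its rank is $O(p^2)$. This is too weak for Mazur's formal immersion argument or for Chabauty's method. It suffices for us because the N\'eron--Tate height of most points of the curve is spread evenly over the Hecke eigenspaces.
\end{enumerate}

The paper is organized as follows. In Section \ref{sec: descent} we find at least $p/10$ Eisenstein eigenspaces in which the Mordell--Weil rank is $O(p)$. In Section \ref{sec: heights} we prove versions of the estimates of Mumford \cite{Mu65} and N\'eron \cite{Ne65} which are uniform in $p$. In Section \ref{sec: near} we deduce that each dyadic range of heights contains $O(p^3)$ rational points. In Section \ref{sec: far} we prove Vojta's inequality \cite{Vo91} for an arbitrary Hecke operator. We combine these results in Section \ref{sec: proof}.

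\subsection{Notation}\label{sec: notation}
Implied constants depend at most on $K$ and $S$, and they are absolute in Sections \ref{sec: heights} and \ref{sec: far}. We assume that $p$ is large in terms of $K$ and $S$; the other primes are treated in Section \ref{sec: proof}.

Let $X$ be the connected curve $X(p)$ over $\ov\Q$, and let $J$ be its Jacobian. The map $j:X\to\mathbf P^1$ is Galois with group $G=\SL_2(\F_p)/\{\pm1\}$. Put
\begin{equation*}
\nu:=\#G=(p^3-p)/2,
\end{equation*}
so that $2g\le\nu$. For $P\in X(\ov\Q)$, let $[P]\in J(\ov\Q)\otimes\R$ be the class of $(P)-(\infty)$. By the theorem of Manin and Drinfeld, $[P]=0$ for every cusp $P$. Let $\br{\ ,\ }$ be the absolute N\'eron--Tate pairing given by the Poincar\'e bundle, and let $\|\cdot\|$ be its norm. Inside pairings and norms we write $P$ for $[P]$.

Let $\T\subset\mathrm{End}(J)\otimes\Q$ be the $\Q$-algebra generated by the Hecke operators $T_\ell$ for primes $\ell\equiv1\pmod p$. It is commutative and commutes with $G$, and its elements are fixed by the Rosati involution. Hence $\T_\R:=\T\otimes\R$ is a product of copies of $\R$, and it acts by self-adjoint operators. We write $\tr T$ for the trace of $T$ on $H_1(X(\C),\R)$.

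For $u\in\F_p^\times$, let $X_E^u$ be the compactified moduli space over $K$ of pairs $(E',\phi)$, where $\phi:E[p]\to E'[p]$ is an isomorphism raising the Weil pairing to the $u$th power. It depends only on $u$ modulo squares. Thus it is enough to bound $\#Y(K)$, where $Y$ is one of these two curves. A suitable basis of $E[p]$ identifies $Y_{\ov\Q}$ with $X$, compatibly with $j$. The action of $\T$ on $\Jac(Y)$ is defined over $K$. We put
\begin{equation*}
\cM:=\Jac(Y)(K)\otimes\R .
\end{equation*}
If $P\in Y(K)$, then $[P]\in\cM$, because the divisor $\nu(P)-j^*(\infty)$ is defined over $K$.

\section{The Eisenstein descent}\label{sec: descent}
The goal of this section is the following.

\begin{theorem}\label{thm: rank}
There are orthogonal idempotents $e_1,\dots,e_m\in\T_\R$, with $p/10\le m\le p$, such that
\begin{equation*}
\tr e_i=2(p-1)\quad\text{and}\quad\dim e_i\cM\ll p\qquad(1\le i\le m).
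\end{equation*}
\end{theorem}

We descend at Eisenstein primes of residue characteristic $p$; compare the work of Gross and Lubin \cite{GL86} at level $p^2$. The congruences are produced by the method of Ash and Stevens \cite{AS86}.

Let $k$ be an even integer with $4\le k<(p+1)/2$. There are at least $p/5$ such $k$. Let $\rho_k$ be the cuspidal representation of $\GL_2(\F_p)$ over $\ov\Q_p$ attached to the Teichm\"uller lift of the character $x\mapsto x^{(p-1)k/2}$ of $\F_{p^2}^\times$. It is self-dual of dimension $p-1$, and its central character is trivial. As $k$ and the character $\chi$ of $\F_p^\times$ vary, the representations $\rho_k\otimes(\chi\circ\det)$ are pairwise non-isomorphic. By \cite[Lem.~3.1.1]{CDT}, the reduction of $\rho_k$ has the two constituents
\begin{equation}\label{eqn: JH}
\sigma_k=\Sym^{k-2}\otimes{\det}^{1-k/2}\quad\text{and}\quad\sigma_k'=\Sym^{p-1-k}\otimes{\det}^{k/2}.
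\end{equation}

Let $\cX$ be the compactified moduli space over $\Q$ of elliptic curves with a basis of the $p$-torsion. Geometrically it consists of $p-1$ copies of $X$, and $\GL_2(\F_p)$ acts on it over $\Q$. Recall the decomposition
\begin{equation}\label{eqn: decomposition}
V_p(\Jac\cX)\otimes\ov\Q_p\simeq\bigoplus_\pi V_\pi\otimes\rho_\pi .
\end{equation}
Here $\pi$ runs over the cuspidal automorphic representations of weight $2$ which are unramified outside $p$, $V_\pi$ is the associated irreducible two-dimensional Galois representation, and $\rho_\pi$ is the space of vectors of $\pi_p$ fixed by $1+pM_2(\Z_p)$. If $\rho_\pi$ contains a cuspidal representation, then $\pi_p$ is supercuspidal of depth zero and $\rho_\pi$ is irreducible. Let $\omega$ be the mod $p$ cyclotomic character.

\begin{lemma}\label{lem: forms}
For each $k$ there is a representation $\pi_k$, with trivial central character, such that $\rho_{\pi_k}=\rho_k$ and the semisimplified reduction of $V_{\pi_k}$ is $\omega^{k/2}\oplus\omega^{1-k/2}$.
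\end{lemma}

\begin{proof}
Let $\Gamma=\SL_2(\Z)$. For $\ell\ne p$, the operator $T_\ell$ acts functorially on $H^i(\Gamma,M)$ for every $\PGL_2(\F_p)$-module $M$. The class of the Eisenstein series of weight $k$ and level $1$ shows that the system of eigenvalues
\begin{equation*}
\ell^{1-k/2}(1+\ell^{k-1})=\ell^{k/2}+\ell^{1-k/2}
\end{equation*}
occurs in $H^1(\Gamma,\sigma_k)$.

Let $\Lambda$ be a stable lattice in $\rho_k$, over the integers of a finite extension of $\Q_p$, and let $\ov\Lambda$ be its reduction. Neither module in \eqref{eqn: JH} has non-zero $\Gamma$-invariants, and $H^2(\Gamma,-)$ vanishes on $\Z[1/6]$-modules. Hence our system occurs in $H^1(\Gamma,\ov\Lambda)$. For the same reasons $H^1(\Gamma,\Lambda)$ is torsion-free, with reduction $H^1(\Gamma,\ov\Lambda)$. By the Deligne--Serre lifting lemma, the system lifts to $H^1(\Gamma,\rho_k)$.

This last group is the multiplicity space of $\rho_k$ in the first cohomology of $\cX(\C)$ with the cusps removed. The cusps contribute nothing, since $\rho_k$ has no non-zero vector fixed by a unipotent subgroup. So the lifted system belongs to a cuspidal $\pi_k$ with $\rho_{\pi_k}=\rho_k$. The assertion on $V_{\pi_k}$ follows from the Eichler--Shimura relation and the theorems of Chebotarev and Brauer--Nesbitt.
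\end{proof}

Let $\Sigma$ consist of $S$ and the places above $p$ and $\infty$. Let $G_\Sigma$ be the Galois group of the maximal extension of $K$ unramified outside $\Sigma$, and write $h^i(M)=\dim H^i(G_\Sigma,M)$. Put $W_n=\Sym^nE[p]$.

\begin{lemma}\label{lem: cohomology}
We have
\begin{equation*}
\sum_{n=0}^{p-2}\bigl(h^1(W_n^\vee)+h^1(W_n\otimes\omega)\bigr)\ll p^2 .
\end{equation*}
\end{lemma}

\begin{proof}
Let $I$ be the module of $\F_p$-valued functions on $E[p]\smallsetminus\{0\}$. Homogeneous polynomials give an injection $\bigoplus_nW_n^\vee\hookrightarrow I$. Hence
\begin{equation*}
\textstyle\sum_n h^1(W_n^\vee)\le h^1(I)+p^2 .
\end{equation*}
Dually, $I\otimes\omega$ surjects onto $\bigoplus_nW_n\otimes\omega$. The group $G_\Sigma$ has $p$-cohomological dimension at most $2$, so the induced map on $H^2$ is surjective. Tate's Euler characteristic formula gives $h^1(M)\le h^0(M)+h^2(M)+[K:\Q]\dim M$. Therefore
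\begin{equation*}
\textstyle\sum_n h^1(W_n\otimes\omega)\le h^2(I\otimes\omega)+O(p^2).
\end{equation*}

The scheme $E[p]\smallsetminus\{0\}$ is the spectrum of a product of fields $F$ with $\sum[F:K]=p^2-1$. By Shapiro's lemma, class field theory and the Kummer sequence, each of $h^1(I)$ and $h^2(I\otimes\omega)$ is
\begin{equation*}
\ll\sum_F\bigl(\dim_{\F_p}\Cl(F)/p+[F:K]\bigr).
\end{equation*}
Each $F/K$ is unramified outside $\Sigma$, and its ramification indices divide $\#\GL_2(\F_p)<p^4$. The exponent of the different at a prime $w$ of ramification index $e$ is at most $e-1+w(e)$. It follows that $\log|\mathrm{disc}\,F|\ll[F:K]\log p$. Minkowski's bound then gives $\log\#\Cl(F)\ll[F:K]\log p$, and so $\dim\Cl(F)/p\ll[F:K]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: rank}]
Let $\lambda_k:\T\to\ov\Q_p$ be the character given by $\pi_k$. If $\pi$ gives the same character, then $V_\pi$ and $V_{\pi_k}$ agree over $\Q(\mu_p)$ by Chebotarev's theorem. By Frobenius reciprocity, $\pi=\pi_k\otimes\chi$ for a Dirichlet character $\chi$ modulo $p$. All these twists are distinct as $k$ and $\chi$ vary. Hence the $\lambda_k$ are distinct, and the $\lambda_k$-eigenspace of \eqref{eqn: decomposition} has dimension $2(p-1)^2$. Each of the $p-1$ components of $\cX$ accounts for $2(p-1)$ dimensions.

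The curve $Y$ is one of the two components of the twist of $\cX/\F_p^\times$ by the representation $\ov\rho$ on $E[p]$. Only the twists of $\pi_k$ with $\chi^2=1$ occur on $\cX/\F_p^\times$. Since $\det\ov\rho=\omega$, both of them contribute the same representation
\begin{equation*}
U_k:=V_{\pi_k}\otimes(\rho_k\circ\ov\rho)
\end{equation*}
of $G_\Sigma$ to the twisted curve. So the $\lambda_k$-eigenspace in the Tate module of $\Jac(Y)$ is a direct summand of $U_k\oplus U_k$. By \eqref{eqn: JH}, Lemma \ref{lem: forms} and the isomorphism $W_n^\vee\simeq W_n\otimes\omega^{-n}$, the reduction of $U_k$ has the same semisimplification as
\begin{equation*}
M_k:=\bigoplus_{n\in\{k-2,\ p-1-k\}}\bigl(W_n^\vee\oplus(W_n\otimes\omega)\bigr).
\end{equation*}
More precisely, the reduction of a tensor product of stable lattices has a filtration whose graded pieces are these four summands, after extension of scalars. Hence $\dim H^1(G_\Sigma,U_k)\le h^1(M_k)$.

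Let $r_k$ be the dimension of the $\lambda_k$-eigenspace of $\Jac(Y)(K)\otimes\ov\Q_p$. As $Y$ has good reduction outside $\Sigma$, the Kummer map gives $r_k\le2h^1(M_k)$. No value of $n$ is used for two different $k$, so $\sum_kr_k\ll p^2$ by Lemma \ref{lem: cohomology}. Thus $r_k\ll p$ for at least half of the values of $k$.

Finally, choose an isomorphism $\ov\Q_p\simeq\C$. It turns these $\lambda_k$ into distinct real characters of $\T$ and does not change the dimensions of their eigenspaces. We take the corresponding idempotents of $\T_\R$.
\end{proof}

\section{Heights on $X(p)$}\label{sec: heights}
We use adelic $\Q$-line bundles in the sense of Zhang \cite{Zh95,YZ}. We work over a number field $F$ over which all the objects at hand are defined. A place $v$ of $F$ has weight $n_v=[F_v:\Q_v]/[F:\Q]$, and heights and intersection numbers are normalized accordingly.

The Hodge index theorem of Faltings and Hriljac (see \cite{YZ17} for the adelic form) says that an integrable adelic line bundle $\ov D$ of degree $0$ on $X$ satisfies
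\begin{equation}\label{eqn: Hodge}
\ov D^2\le-\|D\|^2 .
\end{equation}
In particular, the Cauchy--Schwarz inequality holds for such bundles.

Give $\cO(1)$ on $\mathbf P^1$ the metrics which define the Weil height $h$, and put $\ov\xi:=\nu^{-1}j^*\ov{\cO(1)}$. This bundle is nef of degree $1$, and $\ov\xi{}^2=0$.

\subsection{Discs around a point}
We call $P\in X(\ov\Q)$ \textit{general} if $j_0:=j(P)$ is not $0$, $1728$ or $\infty$. At most $\nu$ points fail to be general. For a general point $P$, put
\begin{equation*}
r_v:=\epsilon_v\min(|j_0|_v,|j_0-1728|_v),\qquad
\epsilon_v:=\begin{cases}|6p|_v^{20}&\text{if $v$ is finite},\\ 1/4&\text{if $v$ is infinite}.\end{cases}
\end{equation*}
We measure the size of $P$ by
\begin{equation}\label{eqn: H}
H(P):=-\sum_vn_v\log r_v=h(j_0)+20\log p+O(1).
\end{equation}
The second equality comes from the product formula for $j_0(j_0-1728)$.

\begin{lemma}\label{lem: discs}
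Over $\C_v$, the preimage in $X$ of the disc $|j-j_0|<r_v$ is a disjoint union of $\nu$ copies of that disc. If $v$ is infinite, the same holds for the radius $4r_v$.
\end{lemma}

\begin{proof}
For infinite $v$ the disc contains no branch point. Let $v$ be finite. Since the covering is Galois, it suffices to find one analytic section.

If $|j_0|>1$, the Tate parameter satisfies $|q/q_0-1|<\epsilon_v$ on the disc. So $q^{1/p}$ is analytic there, and it gives a section.

If $|j_0|\le1$, take a Weierstrass equation over $\cO_{\C_v}$ with unit discriminant and invariant $j_0$. Replace $c_4$ and $c_6$ by
\begin{equation*}
c_4\Bigl(\frac j{j_0}\Bigr)^{1/3}\quad\text{and}\quad c_6\Bigl(\frac{j-1728}{j_0-1728}\Bigr)^{1/2},
\end{equation*}
changing only $a_4$ and $a_6$. By the choice of $\epsilon_v$, we obtain an integral equation over the disc, with invariant $j$ and the same discriminant, which is constant modulo $p^{10}$. By smoothness, a $p$-torsion point of the central fibre extends to a section $s$ which is constant modulo $p^{10}$. Then $ps$ lies in the formal group and vanishes modulo $p^{10}$, so it can be divided by $p$ in the formal group. Subtracting the result from $s$ gives a $p$-torsion section through the given point. Thus a level structure extends over the disc.
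\end{proof}

Let $B_{P,v}$ be the copy which contains $P$. Let $\ov P$ be the divisor $(P)$ with the Green functions
\begin{equation*}
g_{P,v}:=\log\frac{r_v}{|j-j_0|_v}\ \text{ on }B_{P,v},\qquad g_{P,v}:=0\ \text{ elsewhere}.
\end{equation*}
For almost all $v$ this function comes from the smooth model of $X$. For every $v$ its curvature is a probability measure on the boundary of $B_{P,v}$. For any integrable $\ov M$ we have
\begin{equation}\label{eqn: induction}
\ov P\cdot\ov M=h_{\ov M}(P)+\sum_vn_v\int g_{P,v}\,c_1(\ov M)_v .
\end{equation}
It follows that, for distinct general points $P$ and $Q$,
\begin{equation}\label{eqn: intersections}
\ov P^2=-H(P),\qquad\ov P\cdot\ov Q\ge\sum_vn_v\,g_{P,v}(Q)\ge0,\qquad\nu\,\ov P\cdot\ov\xi=h(j_0)+O(1)\le H(P).
\end{equation}
For the last formula, note that the curvature of $\ov{\cO(1)}$ at a finite place is the Gauss point, which lies outside our disc. At an infinite place it is the Haar measure of the unit circle, and the disc meets that circle only if $r_v\le1/3$.

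\begin{proposition}\label{prop: Mumford}
Let $P_1,\dots,P_n$ be distinct general points with $H(P_i)\le B$, and let $m_i\ge0$ be real numbers. Put $\ov D=\sum m_i(\ov P_i-\ov\xi)$. Then
\begin{equation*}
\Bigl\|\sum m_iP_i\Bigr\|^2\le-\ov D^2\le B\sum m_i^2+\frac{2B}\nu\Bigl(\sum m_i\Bigr)^2-\sum_{i\ne i'}m_im_{i'}\,\ov P_i\cdot\ov P_{i'} .
\end{equation*}
\end{proposition}

\begin{proof}
Expand $\ov D^2$, and use \eqref{eqn: Hodge} and \eqref{eqn: intersections}.
\end{proof}

\subsection{The height in a Hecke eigenspace}
For $T\in\T$, let $\ov\cP_T$ be the pull-back to $X\times X$ of the canonically metrized Poincar\'e bundle under $(z,z')\mapsto([z],T[z'])$. Let $\ov L_T$ be its restriction to the diagonal, and put $\ov L:=\ov L_1$. The heights attached to $\ov\cP_T$ and $\ov L_T$ are $\br{z,Tz'}$ and $\br{z,Tz}$, and
\begin{equation*}
\deg L_T=\tr T,\qquad\cP_T^2=-\tr(T^2).
\end{equation*}
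The bundle $\ov L_T$ is nef if $T\ge0$. More generally, any combination of these bundles which corresponds to a positive semidefinite quadratic form on $J\times J$ is nef.

\begin{lemma}\label{lem: canonical}
Let $T\in\T$, and let $P$ and $Q$ be general points.
\begin{enumerate}
\item\label{c1} If $T\ge0$, then $\ov P\cdot\ov L_T=\br{P,TP}+O(\nu^{-1}\tr T)$.
\item\label{c2} If $T\ge0$, then $0\le\ov\xi\cdot\ov L_T\ll p\,\nu^{-1}\tr T$.
\item\label{c3} Suppose that $T^2\le1$. On $B_{P,v}\times B_{Q,v}$, the bundle $\ov\cP_T$ and the pull-backs of $\ov L_T$ and $\ov\xi$ from either factor have nowhere vanishing analytic sections $e$ such that $\log\|e\|$ is constant if $v$ is finite, and varies by $O(1)$ if $v$ is infinite.
\end{enumerate}
\end{lemma}

In \eqref{c3} it is understood that we pass to a multiple of a $\Q$-line bundle and divide $\log\|e\|$ accordingly.

\begin{proof}
Let $v$ be finite. An analytic map from an open polydisc to an abelian variety lifts to the Raynaud extension. Its image there has constant tropicalization and lies over a single residue class of the abelian part. On such a set a canonical metric is a constant multiple of a model metric (cf.\ \cite[Sec.~4]{Gu10}). Also, $\max(1,|j|)$ is constant on $B_{P,v}$. This proves \eqref{c3} for finite $v$, and shows that $c_1(\ov L_T)_v$ has no mass on any open disc in $X$.

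Let $v$ be infinite and $T\ge0$. The measure $c_1(\ov L_T)_v$ is $G$-invariant of mass $\tr T$, and it is a sum of forms $i\,\eta\wedge\ov\eta$ with $\eta$ holomorphic. By Lemma \ref{lem: discs}, the disc of radius $4r_v$ around $P$ has mass at most $\nu^{-1}\tr T$. By the mean value inequality, the density of $c_1(\ov L_T)_v$ on $B_{P,v}$, in the coordinate $j$, is
\begin{equation}\label{eqn: density}
O(r_v^{-2}\nu^{-1}\tr T).
\end{equation}
Together with \eqref{eqn: induction}, this proves \eqref{c1}.

Take $T=1$ in \eqref{eqn: density}. For an orthonormal basis $(\eta_i)$ of the holomorphic differentials, we see that the vector $u(z)=(\int_P^z\eta_i)_i$ has length $O(1)$ on $B_{P,v}$. The same holds at $Q$. On the universal covering of $J\times J$, a canonically metrized bundle has a holomorphic trivialization for which $\log\|e\|$ is a Hermitian form in $(u,u')$. In our cases the eigenvalues of this form are bounded, as $T^2\le1$. Since $\log^+|j|$ varies by $O(1)$ on each disc, \eqref{c3} follows.

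The cusps have height $0$, so
\begin{equation*}
\nu\,\ov\xi\cdot\ov L_T=\sum_vn_v\int\log^+|j|_v\;c_1(\ov L_T)_v .
\end{equation*}
For finite $v$, the region $|j|>1$ is a disjoint union of open discs with parameter $q^{1/p}$, and the integral vanishes. For infinite $v$, let $t$ be the imaginary part in the standard fundamental domain of $\SL_2(\Z)$. Then $\log^+|j|\ll t$. In the region $t\ge1$ around a cusp, we have $\eta=\sum_{n\ge1}a_nq^{n/p}\,dq/q$. Now \eqref{c2} follows from Parseval's formula and the inequality
\begin{equation*}
\int_1^\infty t\,e^{-4\pi nt/p}\,dt\le(1+p)\int_1^\infty e^{-4\pi nt/p}\,dt.\qedhere
\end{equation*}
\end{proof}

\begin{proposition}\label{prop: Neron}
There is an absolute constant $C_1$ such that the following hold for every non-zero $T\ge0$ in $\T_\R$.
\begin{enumerate}
\item\label{n1} If $B\ge C_1p$, then fewer than $\nu$ general points $P$ satisfy
\begin{equation*}
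B\le H(P)\le2B\quad\text{and}\quad\br{P,TP}\le\frac{\tr T}{2\nu}H(P).
\end{equation*}
\item\label{n2} If $P$ is general and $H(P)\ge p^5$, then
\begin{equation*}
\frac{\tr T}{2\nu}H(P)\le\br{P,TP}\le\frac{2\tr T}\nu H(P).
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P_1,\dots,P_n$ be distinct general points with $H(P_i)\le2B$. We claim that
\begin{equation}\label{eqn: Neron}
\frac1n\sum_{i=1}^n\Bigl(\frac\nu{\tr T}\br{P_i,TP_i}-H(P_i)\Bigr)=O\Bigl(p+\sqrt{pB(1+\nu/n)}\Bigr).
\end{equation}
By continuity we may assume that $T\in\T$. The bundles $\ov N=\ov L_T/\tr T-\ov\xi$ and $\ov D=\sum(\ov P_i-\ov\xi)$ have degree $0$. Since $\ov L_T^2\ge0$, Lemma \ref{lem: canonical}\eqref{c2} gives $-\ov N^2\ll p/\nu$. Proposition \ref{prop: Mumford} gives $-\ov D^2\ll B(n+n^2/\nu)$. By \eqref{eqn: H}, \eqref{eqn: intersections} and Lemma \ref{lem: canonical}, the left side of \eqref{eqn: Neron} equals $(\nu/n)\,\ov N\cdot\ov D+O(p)$. So the claim follows from the Cauchy--Schwarz inequality.

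Taking $n=\nu$ in \eqref{eqn: Neron} gives \eqref{n1}. Taking $n=1$ and $B=H(P)$ gives \eqref{n2}.
\end{proof}

\section{Rational points of comparable heights}\label{sec: near}
From here on, a \textit{rational point} means a general point of $Y(K)$.

\begin{lemma}\label{lem: small}
There are $O(p^3)$ rational points with $H(P)\le C_1p$.
\end{lemma}

\begin{proof}
Fix a prime $v\notin S$ of $K$ with $K_v=\Q_\ell$ and $\ell\ge5$. We may assume that $p>4\ell$. Since $E[p]$ is unramified at $v$, the curve $E$ is semistable at $v$. The characteristic polynomial of Frobenius on $E[p]$ has discriminant $a_v^2-4\ell$ or $(\ell-1)^2$, which is non-zero modulo $p$. So Frobenius is not a scalar, and its centralizer in $\PGL_2(\F_p)$ has at most $2(p+1)$ elements.

We sort the points $P$ according to the disc $B_{P,v}$. Since $\epsilon_v=1$, the image of this disc in the $j$-line is determined by the valuations and leading $\ell$-adic digits of $j_0$ and $j_0-1728$. The valuations are $O(p)$, and either they are equal or one of them is zero. So there are $O(p)$ images.

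The group $G$ permutes the discs above a given image simply transitively, and Galois acts on $G$ by conjugation through $\ov\rho$. A disc which contains a rational point is stable under the Galois group of $K_v$. Two stable discs differ by an element of $G$ commuting with Frobenius. Hence only $O(p^2)$ discs $B_{P,v}$ occur.

If two rational points $P\ne Q$ have the same disc, then $|j(P)-j(Q)|_v\le r_v/\ell$. So $\ov P\cdot\ov Q\ge c$ by \eqref{eqn: intersections}, where $c=(\log\ell)/[K:\Q]$. If $n$ points have the same disc, Proposition \ref{prop: Mumford} gives
\begin{equation*}
c\,n(n-1)\le C_1p\,(n+2n^2/\nu).
\end{equation*}
Therefore $n\ll p$.
\end{proof}

\begin{proposition}\label{prop: near}
Let $B\ge C_1p$, and let $Z$ be the set of rational points with $B\le H(P)\le2B$. Then $\#Z\ll\nu$. Moreover, for every $x\in\cM$,
\begin{equation}\label{eqn: Bessel}
\sum_{P\in Z}\frac{\br{x,P}^2}{H(P)}\ll\|x\|^2 .
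\end{equation}
\end{proposition}

\begin{proof}
Let $e=e_1$ be as in Theorem \ref{thm: rank}. Embed $e\cM$ isometrically in $\R^r$, where $r=C_2p$ and $C_2$ is a positive integer depending only on $K$ and $S$. By Proposition \ref{prop: Neron}\eqref{n1}, after removing fewer than $\nu$ points from $Z$ we are left with a set $Z'$ on which $\|eP\|^2\ge(p-1)B/\nu$.

Let $w$ be a uniformly random unit vector of $\R^r$. For a fixed unit vector $u$, the law of $\sqrt r\,\br{w,u}$ tends to the standard Gaussian as $r\to\infty$. So for each $P\in Z'$, the inequality
\begin{equation*}
\br{w,eP}\ge\sqrt{8B/\nu}
\end{equation*}
holds with probability $\gg1$. Hence there is a $w$ for which it holds at $n\gg\#Z'$ points $P_1,\dots,P_n$. As $e$ is an orthogonal projection, Proposition \ref{prop: Mumford} gives
\begin{equation*}
\frac{8Bn^2}\nu\le\Bigl\|\sum eP_i\Bigr\|^2\le\Bigl\|\sum P_i\Bigr\|^2\le2Bn+\frac{4Bn^2}\nu .
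\end{equation*}
Thus $n\le\nu/2$, and $\#Z\ll\nu$.

Now let $(m_P)_{P\in Z}$ be real numbers. Apply Proposition \ref{prop: Mumford} to their positive and negative parts separately. Since $(\sum|m_P|)^2\ll\nu\sum m_P^2$, we get $\|\sum m_PP\|^2\ll B\sum m_P^2$. Inequality \eqref{eqn: Bessel} is the same bound for the adjoint operator.
\end{proof}

\section{Points of distant heights}\label{sec: far}
In this section we prove the following form of Vojta's inequality.

\begin{theorem}\label{thm: Vojta}
Let $P$ and $Q$ be general points with $H(Q)\ge p^{14}$ and $H(P)\ge p^{9}H(Q)$. For every $T\in\T_\R$,
\begin{equation*}
\br{P,TQ}\le\frac{13}\nu\sqrt{\tr(T^2)\,H(P)H(Q)} .
\end{equation*}
\end{theorem}

The proof follows Vojta \cite{Vo91}. As in Yuan's version of that argument \cite{Yu25}, the small section comes from the arithmetic Siu inequality. We begin with a form of Dyson's lemma (cf.\ \cite{Vo89}).

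Fix a point of $X\times X$, local coordinates $t_1,t_2$ on the two factors, and weights $w_1,w_2>0$. For an effective divisor $D$, let $w(D)$ be the least value of $i_1w_1+i_2w_2$ among the monomials $t_1^{i_1}t_2^{i_2}$ of a local equation of $D$. This is additive in $D$, so it extends to $\Q$-divisors.

\begin{lemma}\label{lem: Dyson}
Let $D$ be an effective $\Q$-divisor, of degree $d_1>0$ on $X\times\{\mathrm{pt}\}$ and degree $d_2>0$ on $\{\mathrm{pt}\}\times X$. Put $\delta=D^2+2gd_1^2$. Then $\delta\ge0$, and
\begin{equation*}
w(D)\le w_2d_1+\sqrt{w_1w_2\delta}+\delta\max(w_1/d_2,\ w_2/d_1).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\alpha\le d_1$ and $\beta\le d_2$ be the total multiplicities in $D$ of the fibres $\{\mathrm{pt}\}\times X$ and $X\times\{\mathrm{pt}\}$, respectively. Let $D'=\sum m_CC$ be what remains when these fibres are removed. Then
\begin{equation}\label{eqn: fibres}
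D'^2=D^2-2\alpha d_2-2\beta d_1+2\alpha\beta\le D^2-\alpha d_2-\beta d_1 .
\end{equation}
Let $d_C\ge1$ be the degree of $C$ on $X\times\{\mathrm{pt}\}$. We have $\sum m_Cd_C\le d_1$, and in particular $m_C\le d_1$.

Two germs without a common component, of weighted orders $a$ and $a'$, have intersection multiplicity at least $aa'/(w_1w_2)$. So $w_1w_2\,C\cdot C'\ge w(C)w(C')$ for $C\ne C'$.

If $f$ is a local equation of $C$, then $(\partial f/\partial t_2)\,dt_2$ defines a global section of $\cO(C)\otimes\mathrm{pr}_2^*\Omega_X$ on $C$. It is non-zero because $C$ is not a fibre. Hence
\begin{equation*}
w_1w_2\,(C^2+2g\,d_C)\ge\max\bigl(0,\ w(C)(w(C)-w_2)\bigr).
\end{equation*}
Summing these inequalities with the coefficients $m_Cm_{C'}$, we obtain
\begin{equation*}
w_1w_2\,(D'^2+2gd_1^2)\ge\max\bigl(0,\ w(D')(w(D')-w_2d_1)\bigr).
\end{equation*}
With \eqref{eqn: fibres}, this gives $\alpha d_2+\beta d_1\le\delta$ and $w(D')\le w_2d_1+\sqrt{w_1w_2\delta}$. To conclude, note that $w(D)\le w(D')+\alpha w_1+\beta w_2$.
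\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: Vojta}]
By continuity and homogeneity, we may assume that $T\in\T$ and that $\tau:=\tr(T^2)$ lies in $[1/2,1]$. In particular $T^2\le1$. Put $A=\sqrt{H(P)H(Q)}$. It suffices to prove that $\br{P,TQ}\le9A/\nu$.

Choose a rational number $y$ with $1\le y\sqrt{H(Q)/H(P)}\le2$, so that $y^2\ge\nu^3$. Put
\begin{equation*}
d_2=y+\frac\tau2\quad\text{and}\quad d_1=\frac{\tau+\nu^{-2}}{2d_2},\qquad\text{so that}\quad\frac1{8y}\le d_1\le\frac1y .
\end{equation*}
We denote pull-backs from the two factors of $X\times X$ by superscripts. Define
\begin{equation*}
\ov N=\tfrac12\ov L^{(1)}-\ov\cP_T+\tfrac12\ov L_{T^2}^{(2)}+y\,\ov\xi^{(2)},\qquad
\ov W=\Bigl(\frac12-\frac{d_1}{2g}\Bigr)\ov L^{(1)},\qquad\ov V=\ov N-\ov W .
\end{equation*}
The first three terms of $\ov N$ correspond to the form $\frac12\|z-Tz'\|^2$, so $\ov N$ is nef. So is $\ov W$. The bundle $V$ has degrees $d_1$ and $d_2$ on the two families of fibres, and
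\begin{equation*}
V^2=2d_1d_2-\tau=\nu^{-2}.
\end{equation*}
By Proposition \ref{prop: Neron}\eqref{n2},
\begin{equation}\label{eqn: height}
h_{\ov V}(P,Q)\le\frac{2d_1H(P)+(1+y)H(Q)}\nu-\br{P,TQ}\le\frac{5A}\nu-\br{P,TQ}.
\end{equation}

First we find a small section. Yuan's theorem \cite[Th.~2.2]{Yu08} (see \cite[Th.~5.2.2]{YZ} for adelic bundles) says that the difference of two nef bundles $\ov N'$ and $\ov W$ on a surface has arithmetic volume at least $\ov N'^3-3\ov N'^2\cdot\ov W$. Let $\ov N'$ be $\ov N$ with its archimedean metrics rescaled so that all heights increase by $c\ge0$. Since $\ov N^3\ge0$ and $W^2=0$, the lower bound is at least $3cV^2-3\ov N^2\cdot\ov W$.

The bundle $\ov L^{(1)}+\ov L^{(2)}+y\ov\xi^{(2)}-\ov N$ is nef because $T^2\le1$. Therefore
\begin{equation*}
\ov N^2\cdot\ov W\le\bigl(\ov L^{(1)}+\ov L^{(2)}+y\ov\xi^{(2)}\bigr)^2\cdot\ov L^{(1)}=(6g+2y)\,\ov L^2+4gy\,\ov L\cdot\ov\xi .
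\end{equation*}
We have $\ov L\cdot\ov\xi\ll p$ by Lemma \ref{lem: canonical}\eqref{c2}. Applying \eqref{eqn: Hodge} to $\ov L-2g\ov\xi$ gives $\ov L^2\le4g\,\ov L\cdot\ov\xi$. Hence $\ov N^2\cdot\ov W\ll p\nu y$, and the volume is positive for some $c\ll p^{10}y$. So for some $n\ge1$ there is a non-zero section $s$ of $nV$ with
\begin{equation}\label{eqn: section}
\sum_vn_v\log\|s\|_{v,\sup}\le O(np^{10}y).
\end{equation}

Next we show that $s$ vanishes to high order at $(P,Q)$ if $\br{P,TQ}$ is large. We use the coordinates $t_1=j-j(P)$ and $t_2=j-j(Q)$, with the weights $w_1=H(P)$ and $w_2=H(Q)$. Put $D=\frac1n\mathrm{div}(s)$. Let $t_1^{i_1}t_2^{i_2}$ be a monomial of least weight in $s$. Its coefficient is a non-zero element $s_0$ of the fibre of $nV$ at $(P,Q)$, and it does not depend on the local trivialization. By Cauchy's inequality on $B_{P,v}\times B_{Q,v}$ and Lemma \ref{lem: canonical}\eqref{c3},
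\begin{equation*}
\log\|s_0\|_v\le\log\|s\|_{v,\sup}-i_1\log r_v(P)-i_2\log r_v(Q)+O(ny),
\end{equation*}
where the error term is absent if $v$ is finite. Summing over $v$ and using \eqref{eqn: H} and \eqref{eqn: section}, we find that
\begin{equation*}
-h_{\ov V}(P,Q)\le w(D)+O(p^{10}y).
\end{equation*}
Since $y\le2A/H(Q)\le2Ap^{-14}$, the error term is at most $A/\nu$. By \eqref{eqn: height},
\begin{equation*}
\br{P,TQ}\le w(D)+6A/\nu .
\end{equation*}

Finally, we apply Lemma \ref{lem: Dyson}. We have
\begin{equation*}
\delta\le\nu^{-2}+\nu y^{-2}\le2\nu^{-2},\qquad w_2d_1\le2A/y^2,\qquad\max(w_1/d_2,\ w_2/d_1)\le16A .
\end{equation*}
Hence $w(D)\le3A/\nu$, and the theorem follows.
\end{proof}

\begin{corollary}\label{cor: far}
Let $P$ and $Q$ be as in Theorem \ref{thm: Vojta}, and let $e_1,\dots,e_m$ be as in Theorem \ref{thm: rank}. Then
\begin{equation*}
\sum_{i=1}^m\br{e_iP,e_iQ}^2\ll\frac p{\nu^2}\,H(P)H(Q).
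\end{equation*}
\end{corollary}

\begin{proof}
Put $c_i=\br{e_iP,e_iQ}$ and apply the theorem to $T=\sum c_ie_i$. For this operator, $\br{P,TQ}=\sum c_i^2$ and $\tr(T^2)=2(p-1)\sum c_i^2$.
\end{proof}

\section{Proof of the main theorem}\label{sec: proof}
Unit vectors in a space of dimension $O(p)$ have mean square inner product $\gg1/p$. By Corollary \ref{cor: far}, points of distant heights achieve only $O(1/p^2)$, on average over our eigenspaces. So the pairs of comparable height must make up the difference, and Proposition \ref{prop: near} limits what they can contribute.

\begin{proof}[Proof of Theorem \ref{thm: main}]
For a fixed $p\ge7$, Hermite's theorem leaves finitely many possibilities for $E[p]$, and each of the resulting curves $Y$ has finitely many $K$-points by Faltings' theorem. So we may assume that $p$ is large. By Section \ref{sec: notation}, we must show that $\#Y(K)\ll\nu\log p$.

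At most $\nu$ points are not general. By Lemma \ref{lem: small} and Proposition \ref{prop: near}, there are $O(\nu\log p)$ rational points with $H(P)\le p^{14}$. Let $Z$ be any finite set of rational points with $H(P)>p^{14}$, and let $n=\#Z$. For $P\in Z$ and $1\le i\le m$, put
\begin{equation*}
u_{P,i}:=\frac{e_i[P]}{\sqrt{H(P)}}\in e_i\cM .
\end{equation*}
By Proposition \ref{prop: Neron}\eqref{n2}, we have $\|u_{P,i}\|^2\asymp p/\nu$. We estimate
\begin{equation*}
\Omega:=\sum_{i=1}^m\ \sum_{P,Q\in Z}\br{u_{P,i},u_{Q,i}}^2
\end{equation*}
in two ways.

For a symmetric matrix of rank at most $r$, the sum of the squares of the entries is at least the square of the trace divided by $r$ (the Welch bound). By Theorem \ref{thm: rank}, the Gram matrix of $(u_{P,i})_{P\in Z}$ has rank $O(p)$, and $m\ge p/10$. Hence
\begin{equation}\label{eqn: lower}
\Omega\gg\frac mp\Bigl(\frac{np}\nu\Bigr)^2\gg\frac{n^2p^2}{\nu^2}.
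\end{equation}

Call a pair $(P,Q)$ \textit{distant} if one of $H(P)$ and $H(Q)$ is at least $p^9$ times the other. By Corollary \ref{cor: far}, the distant pairs contribute $O(n^2p/\nu^2)$ to $\Omega$. For fixed $P$ and $i$, the remaining points $Q$, including $P$ itself, lie in $O(\log p)$ dyadic ranges of heights. By \eqref{eqn: Bessel} with $x=u_{P,i}$, they contribute $O(p\,\nu^{-1}\log p)$. Therefore
\begin{equation}\label{eqn: upper}
\Omega\ll\frac{n^2p}{\nu^2}+\frac{np^2\log p}\nu .
\end{equation}
As $p$ is large, the first term of \eqref{eqn: upper} is negligible against \eqref{eqn: lower}. We conclude that $n\ll\nu\log p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: Fermat}]
For each $p\ge7$ there are finitely many solutions, by \cite{DG95}. So we may assume that $p>163$ and $p\nmid abc$. To a solution we attach the curve
\begin{equation*}
E:\quad\mathsf Y^2=\mathsf X^3+3aby\,\mathsf X+2a^2bx,
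\end{equation*}
for which $c_4=-144aby$ and $\Delta=-1728a^3b^2cz^p$. At each prime not dividing $6abc$, this curve is semistable and the valuation of its minimal discriminant is divisible by $p$. Thus $E[p]$ is unramified outside $6abcp$ and finite at $p$. It is irreducible by \cite{M78}.

By the modularity theorem \cite{BCDT} and Ribet's level lowering theorem \cite{Ri90}, $E[p]$ arises from a newform of weight $2$ whose level is bounded in terms of $abc$. So the number of possibilities for $E[p]$ is bounded independently of $p$. By Theorem \ref{thm: main}, there are $O(p^3\log p)$ possibilities for $E$. Since
\begin{equation*}
\frac{j(E)}{1728-j(E)}=\frac{by^3}{ax^2}
\end{equation*}
and $\gcd(x,y)=1$, the curve determines the solution up to the sign of $x$. This proves the first assertion. The second follows by summing over the primes $p\le\log B/\log2$.
\end{proof}

\end{document}
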